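\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\calA}{{\cal A}}
\newcommand{\calS}{{\mathfrak S}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\proof}{\noindent{\em Proof. }}
\newcommand{\ebew}{\hfill$\Box$\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{The Kodaira Dimension of Moduli Spaces\\ of Polarized Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper is concerned with the moduli space $\calA_t$ of complex abelian surfaces with a polarization of type $(1,t)$. It is the quotient of Siegel space $\calS_2$ by the paramodular group $\Gamma_t$. The spaces with level structure of canonical type, whose Chern numbers were computed by Zintl \cite{Z} for $t$ prime, are finite covers of it. Behind such computations stands the question of where these threefolds lie in the birational classification; see \cite{HS2} for a survey.

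Answers were known for small $t$ and for large $t$ of a special shape. The space $\calA_t$ is unirational for $t\le12$ and $t=14,16,18,20$; see Gross and Popescu \cite{GP}. Gritsenko \cite{G} showed that the geometric genus is positive for all other $t$, except possibly $15,24,30,36$. General type was proved for $t=p^2$ with $p\ge11$ prime \cite{O,GS}, and for primes $t\ge37$ other than $41,47,59,71$ \cite{S1,E}. With level structure it holds for all primes $t\ge37$ \cite{HS1,GH1}. As Sankaran points out in \cite{S2}, general type had not been excluded for any prime $t\ge13$, and nothing was known for $t=15,24,30,36$. We answer the question for every $t$.

\medskip\noindent{\bf Theorem.} {\em The Kodaira dimension of $\calA_t$ is
\[
\begin{array}{rl}
-\infty&\mbox{for } t\le12 \mbox{ and } t=14,15,16,18,20,24,30,36,\\[1mm]
0&\mbox{for } t=13,17,19,21,22,23,25,26,27,28,32,35,40,42,48,60,\\[1mm]
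1&\mbox{for } t=29,31,33,34,38,39,44,45,50,54,56,\\[1mm]
2&\mbox{for } t=41,47,49,52,55,63,66,72,84,90.
\end{array}
\]
For all other $t$ the space $\calA_t$ is of general type.}\medskip

So exactly $57$ of these spaces are not of general type. For $t>90$ both $\calA_t$ and all its finite covers are of general type. The border between the last two classes is not decided by the number of canonical forms in Gritsenko's construction. There are three of them for both $t=46$ and $t=47$, and only two for $t=72$.

In the first part we bound the plurigenera from above. The lowest cases follow by evaluating the first Fourier--Jacobi coefficient at torsion points. This is in the spirit of \cite{EZ} and of Aoki's estimates \cite{A}; see also \cite{LW}. The cases of Kodaira dimension two need a different idea. We find a modular curve $X_0(d)$ whose cusps meet the toroidal boundary in such a way that the valence formula is sharp for the normal derivatives of every order. Restriction to modular curves was used for other purposes by Poor and Yuen \cite{PY}.

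In the second part we prove the matching lower bounds. Most $t$ are covered by Gritsenko's low weight cusp form trick, which we make independent of any analysis of singularities. For the rest we use the theta blocks of Gritsenko, Skoruppa and Zagier \cite{GSZ}. They yield either a quadratic relation which holds on the boundary but not on $\calA_t$, or an isolated base point of the canonical system. The tables involve only integer arithmetic, and we give the rules by which each entry can be checked.

\section*{Part I: Upper bounds}
\setcounter{section}{1}

We use the orthogonal description of $\Gamma_t$ from \cite{GH2}. Let $N=\ZZ^3$ with the quadratic form
\[ Q(x,y,z)=xz-ty^2 \]
and the bilinear form $(v,v')=Q(v+v')-Q(v)-Q(v')$. Let $N^+$ be the set of vectors with $Q\ge0$ and $x+z>0$. Put $L=U\oplus N$, where $U$ is a hyperbolic plane with standard basis $e,f$. A point of $\calS_2$ with entries $\tau_1,\tau_2,\tau_3$ is identified with $Z=(\tau_1,\tau_2,t\tau_3)\in N\otimes\CC$ and with the isotropic vector $e+Z-Q(Z)f$. Then $\Gamma_t/\pm1$ is the subgroup of ${\rm SO}^+(L)$ acting trivially on $L^\ast/L$. Modular forms of weight $k$ are invariant functions of degree $-k$ on the cone over $\calS_2$.

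Write $\ee(x)=\exp(2\pi ix)$. A modular form has an expansion
\[ \Phi(Z)=\sum_T a(T)\,\ee(\langle T,Z\rangle),\qquad \langle(s,r,m),(x,y,z)\rangle=sx-ry+mz, \]
over integral $T=(s,r,m)$ with $s,m\ge0$ and $r^2\le4tsm$. For $v\in N^+$ let $\ord_v\Phi$ be the least value of $\langle T,v\rangle$ with $a(T)\ne0$.

We call a form $\Phi$ of weight $3n$ {\em $n$-canonical} if $\Phi\,(dZ)^n$ is regular on a smooth projective model of $\calA_t$. The dimension of the space of these forms is the plurigenus $P_n$. A primitive $v\in N^+$ defines a toroidal boundary divisor $D_v$, along which $\Phi\,(dZ)^n$ has order $\ord_v\Phi-n$. Thus an $n$-canonical form satisfies
\begin{equation}\label{ord}
\ord_v\Phi\ge n\qquad\mbox{for all } v\in N^+ .
\end{equation}
The same holds at every other zero-dimensional cusp, for each positive vector in its lattice of translations \cite[Ch.~IV]{AMRT}.

Put $v_1=(0,0,1)$ and $D=D_{v_1}$. We say that $\Phi\ne0$ {\em vanishes on $D$} if $\ord_{v_1}\Phi>n$. If no pluricanonical form vanishes on $D$, then $\kappa(\calA_t)\le2$. To prove that none does, it suffices to consider forms which are {\em invariant} under ${\rm O}^+(L)$. Indeed, the finitely many conjugates $\Phi|g$ are again $n$-canonical, and their product vanishes on $D$ if $\Phi$ does.

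Now let $\phi=\sum c(s,r)q^s\zeta^r\ne0$ be a Jacobi form of weight $k$ and index $M$ in the variables $(\tau_1,\tau_2)$. Here $q=\ee(\tau_1)$ and $\zeta=\ee(-\tau_2)$. Let $\mu_l$ be its order of vanishing along the torsion points of exact order $l$, and put
\[ h_{x,y}=\min\{sx-ry:\ c(s,r)\ne0\}. \]

\begin{lemma}\label{val}
{\rm(a)} We have
\[
\begin{array}{rcl}
k+\mu_1&\ge&12h_{1,0}\\
k+\mu_2&\ge&4h_{1,0}+4h_{2,1}+2M\\
k+\mu_3&\ge&3h_{1,0}+3h_{3,1}+M\\
k+\mu_4&\ge&2h_{1,0}+h_{2,1}+2h_{4,1}+M\\
k+\mu_5&\ge&2h_{1,0}+h_{5,1}+h_{5,2}+M\\
k+\mu_6&\ge&h_{1,0}+h_{2,1}+h_{3,1}+h_{6,1}+M\\
2k+2\mu_7&\ge&3h_{1,0}+h_{7,1}+h_{7,2}+h_{7,3}+2M .
\end{array}
\]
If the $l$-th line is an equality, then $\partial_{\tau_2}^{\mu_l}\phi(\tau_1,1/l)$ has $q$-order exactly $h_{1,0}$.

{\rm(b)} If $(l,y)=(x',y')+(x'',y'')$ with $x',x''>0$ and $x'y''-x''y'=\pm1$, then $h_{l,y}\ge h_{x',y'}+h_{x'',y''}+\mu_l$.
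\end{lemma}

\proof
(a) For $(\alpha,\beta)\in(\QQ/\ZZ)^2$ of exact order $l$ consider the function
\[ q^{M\alpha^2}\,\partial_{\tau_2}^{\mu_l}\phi(\tau_1,\alpha\tau_1+\beta). \]
These functions are nonzero. Up to roots of unity they are permuted by ${\rm SL}_2(\ZZ)$ acting in weight $k+\mu_l$; compare \cite[Thm.~1.3]{EZ}. For $\alpha=\pm y/x$ the $q$-order is at least $h_{x,y}/x+My^2/x^2$. By the valence formula for their product, the average of their $q$-orders is at most $(k+\mu_l)/12$. Counting the points with given $\alpha$ yields the seven lines. In the case of equality each lower bound is attained, in particular the one for $\alpha=0$.

(b) The terms of $\phi$ with $sl-ry=h_{l,y}$ form a monomial times a polynomial in $q^y\zeta^l$. This polynomial vanishes to order at least $\mu_l$ at $1$. So there are two such terms whose exponents differ by $\lambda\cdot(y,l)$ with $\lambda\ge\mu_l$. Adding $(y,l)$ raises one of $sx'-ry'$ and $sx''-ry''$ by $1$ and lowers the other by $1$. Evaluate each at the end where it is smaller.
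\ebew

We apply this to the first nonzero Fourier--Jacobi coefficient $\phi$ of an $n$-canonical form $\Phi$. Put $m=\ord_{v_1}\Phi\ge n$. Then $k=3n$, $M=mt$ and
\begin{equation}\label{h}
h_{x,y}\ \ge\ \ord_{(x,y,z)}\Phi-mz\ \ge\ n-mz,\qquad z=\lceil ty^2/x\rceil .
\end{equation}
If $\Phi$ is invariant we also have $h_{1,0}\ge m$, since exchanging $x$ and $z$ is an isometry.

\begin{prop}\label{low}
For the values of $t$ in the first line of the theorem all $P_n$ vanish. For those in the second line $P_n\le1$ for all $n$.
\end{prop}

\proof
Let $\Phi\ne0$ be invariant and put $\delta=m-n$. Lemma \ref{val}(a) and (\ref{h}) give
\[
\begin{array}{lll}
\mu_1\ge9m+3\delta,\quad&\mu_2\ge m\,b_2-\delta,\quad&\mu_3\ge m\,b_3,\\
\mu_4\ge m\,b_4,&\mu_5\ge m\,b_5+\delta,&\mu_6\ge m\,b_6 .
\end{array}
\]
Here $b_2,b_3,b_4$ are listed in table 1. For $l=5,6$ we put $b_l=1$ if $l$ divides $t$, and $b_l=0$ otherwise. As a function of $\tau_2$ the form $\phi$ has $2mt$ zeros modulo periods, so
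\[ 2mt\ \ge\ \mu_1+3\mu_2+8\mu_3+12\mu_4+24\mu_5+24\mu_6\ \ge\ 2m\,t_0+24\delta , \]
where $2t_0=9+3b_2+8b_3+12b_4+24b_5+24b_6$.

\medskip\noindent{\em Table 1:} Forced multiplicities
\[
\begin{array}{c|cccccccccccc}
t\bmod12&1&2&3&4&5&6&7&8&9&10&11&0\\ \hline
b_2&3&5&3&5&3&5&3&5&3&5&3&5\\
b_3&1&2&3&1&2&3&1&2&3&1&2&3\\
b_4&0&1&1&2&0&1&1&2&0&1&1&2\\ \hline
t_0-12b_5&13&26&27&28&17&42&19&32&21&22&23&48
\end{array}
\]

The first line of the theorem is the list of all $t<t_0$. For these the inequality is a contradiction.

The second line is the list of all $t=t_0$. For these we get $\delta=0$, so no pluricanonical form vanishes on $D$. The estimates now apply with $m=n$ to every $n$-canonical $\Phi\ne0$, and they are equalities. Hence the coefficient of $q^n$ in $\partial_{\tau_2}^{9n}\phi(\tau_1,0)$ is never zero. It depends linearly on $\Phi$, so $P_n\le1$.
\ebew

We turn to modular curves. Let $v\in N^+$ with $d=Q(v)$ positive and squarefree. We call $v$ {\em admissible} if $d$ is $1$ or a prime, or if $d$ is a product of two primes one of which divides $(v,N)$. Near the curve $C_v=\{\tau v\}$ we expand
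\[ \Phi(\tau v+u)=\sum_j\Phi_j(\tau,u)=\sum_h\ee(h\tau)f_h(u),\qquad u\in v^\perp\subset N\otimes\CC . \]
Here $\Phi_j$ is homogeneous of degree $j$ in $u$, and $f_h$ is the finite sum of the terms $a(T)\ee(\langle T,u\rangle)$ with $\langle T,v\rangle=h$.

\begin{lemma}\label{curve}
Let $\Phi$ have weight $k$ and vanish to order at least $j$ along $C_v$. Then the coefficients of $\Phi_j$ are modular forms of weight $2k+2j$ for $\Gamma_0(d)$. If $v$ is admissible, then for each Atkin--Lehner involution $w$ there is a $g\in{\rm O}^+(L)$ preserving $C_v$ with $\Phi_j|w=\pm(\Phi|g)_j$.
\end{lemma}

\proof
The group $\Gamma_0(d)$ and its Atkin--Lehner involutions act on $\Lambda=U\oplus\ZZ v$ by the symmetric square representation. On $\Lambda^\ast/\Lambda=\ZZ/2d$ the group $\Gamma_0(d)$ acts trivially, and $w_d$ acts as $-1$. So they extend to $L$ by $+1$ and $-1$ on $\Lambda^\perp$ respectively, and $\Gamma_0(d)$ lands in $\Gamma_t/\pm1$.

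For a prime $p|d$, the involution $w_p$ multiplies by a number congruent to $1$ modulo $2d/p$. If $p$ divides $(v,N)$, then the image of $L$ in $\ZZ/2d$ consists of multiples of $p$. Hence $w_p$ extends by $+1$.

The isometry attached to a matrix $\gamma$ of determinant $1$ with automorphy factor $J$ sends the vector of $\tau v+u$ to $J^2$ times the vector of $(\gamma\tau)v\pm J^{-2}u+O(|u|^2)$. Both claims follow.
\ebew

The Atkin--Lehner involutions permute the cusps transitively. A nonzero form of weight $2k+2j$ with order at least $h$ at every cusp satisfies
\begin{equation}\label{beta}
\beta_d\,h\le k+j,\qquad \beta_d=6\prod_{p|d}\frac2{p+1}.
\end{equation}
We have $\beta_1=6$, $\beta_2=4$, $\beta_5=\beta_6=2$ and $\beta_{14}=\beta_{15}=1$.

\begin{prop}\label{triangle}
Suppose that $v_1+v_2+v_3=\beta_dv$, where $v$ is admissible and $v_1,v_2,v_3\in N^+$ are linearly independent. Then no pluricanonical form vanishes on $D$. This applies to the nine values of $t$ in table 2.
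\end{prop}

\noindent{\em Table 2:} Modular curves giving $\kappa\le2$
\[
\begin{array}{c|c|ccc}
t&d&v&v_2&v_3\\ \hline
47&2&(5,2,38)&(8,3,53)&(12,5,98)\\
52&2&(5,2,42)&(7,3,67)&(13,5,100)\\
63&2&(5,1,13)&(9,2,28)&(11,2,23)\\
49&5&(6,1,9)&(5,1,10)&(7,1,7)\\
55&5&(6,1,10)&(5,1,11)&(7,1,8)\\
72&5&(7,1,11)&(6,1,12)&(8,1,9)\\
90&6&(8,1,12)&(7,1,13)&(9,1,10)\\
66&14&(8,3,76)&(3,1,22)&(5,2,53)\\
84&15&(9,2,39)&(4,1,21)&(5,1,17)
\end{array}
\]

\proof
Let $\Phi\ne0$ be invariant and $n$-canonical, with order exactly $j$ along $C_v$. Let $h$ be the least order at $\infty$ of a coefficient of $\Phi_j$. By lemma \ref{curve} that coefficient has order $h$ at every cusp. So $\beta_dh\le3n+j$.

The function $f_h$ vanishes to order exactly $j$ at $u=0$. Write $u=\sum u_iv_i$, and put $X_i=\ee(u_i)$ and $o_i=\ord_{v_i}\Phi$. Then $f_h$ is $X_1^{o_1}X_2^{o_2}X_3^{o_3}$ times a homogeneous polynomial of degree $\beta_dh-o_1-o_2-o_3$. This polynomial has multiplicity $j$ at $(1:1:1)$. Hence
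\[ j\ \le\ \beta_dh-(o_1+o_2+o_3)\ \le\ j+3n-(o_1+o_2+o_3). \]
By (\ref{ord}) all $o_i$ are equal to $n$.
\ebew

Two further values require a pair of curves.

\begin{prop}\label{pair}
For $t=41$ and $t=44$ no pluricanonical form vanishes on $D$.
\end{prop}

\proof
For $t=41$ put $v=(3,1,14)$ and $v_2=(5,2,33)$. For $t=44$ put $v=(3,1,15)$ and $v_2=(4,1,11)$. In both cases $v,v_1,v_2$ is a basis of $N$ contained in $N^+$, and
\[ Q(v)=1,\qquad (v,v_1)=3,\qquad (v,v_2)=5 . \]
Let $\Phi\ne0$ be $n$-canonical and $h=\ord_v\Phi$. Up to a unit, $f_h$ is a Laurent polynomial in $X_i=\ee(u_i)$, where $u\equiv u_1v_1+u_2v_2$ modulo $v$. The vectors $v_i'=(v,v_i)v-v_i$ lie in $N^+$. So the width of $f_h$ in $X_i$ is at most $(v,v_i)h-\ord_{v_i}\Phi-\ord_{v_i'}\Phi$. By (\ref{ord}) the two widths add up to at most $8h-3n-\ord_{v_1}\Phi$.

By (\ref{beta}) the order of $\Phi$ along $C_v$ is at least $6h-3n$. The same bound then holds for the multiplicity of $f_h$ at $(1,1)$.

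The point $(-1,-1)$ belongs to the curve $\{\tau v+\frac12b\}$, where $b=v_1+v_2-4v$ is orthogonal to $v$. Since $Q(b)$ is $-10$ or $-12$, the isotropic vector $e'=2e+b-\frac12Q(b)f$ lies in $L$. The curve consists of the vectors $\frac12e'+\tau v-\tau^2f$. The Eichler transvections attached to $(f,v)$ and $(e',v)$ lie in $\Gamma_t/\pm1$. Up to inversion they act on the curve as $\tau\mapsto\tau+1$ and $\tau\mapsto\tau/(2\tau+1)$, and they generate $\Gamma_0(2)/\pm1$.

Let $j'$ be the order of $\Phi$ along this curve. As in lemma \ref{curve}, its leading term has weight $6n+2j'$ for $\Gamma_0(2)$. It has order at least $h$ at $\infty$. It has order at least $n$ at $0$, by (\ref{ord}) for the cusp $e'$. So $(3n+j')/2\ge h+n$, and $f_h$ has multiplicity at least $2h-n$ at $(-1,-1)$.

Now intersect $f_h=0$ with a general curve of bidegree $(1,1)$ through both points. This gives
\[ (6h-3n)+(2h-n)\ \le\ 8h-3n-\ord_{v_1}\Phi , \]
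that is $\ord_{v_1}\Phi\le n$.
\ebew

\begin{prop}\label{one}
For the values of $t$ in the third line of the theorem $\kappa(\calA_t)\le1$.
\end{prop}

\proof
We first show that no pluricanonical form vanishes on $D$. Let $\Phi\ne0$ be invariant.

\underline{Case a:} $t=31$. Use the line $l=5$ of lemma \ref{val}(a), and part (b) for $(5,1)=(1,0)+(4,1)$. Then $\mu_5$ cancels, and (\ref{h}) gives
\[ 3n\ge3h_{1,0}+h_{4,1}+h_{5,2}+M\ge3m+2n-(8+25-31)m=m+2n . \]

\underline{Case b:} $t=56$. Use $l=7$ with $(7,2)=(4,1)+(3,1)$ and $(7,3)=(5,2)+(2,1)$:
\[
\begin{array}{rcl}
6n&\ge&3h_{1,0}+h_{7,1}+h_{4,1}+h_{3,1}+h_{5,2}+h_{2,1}+2M\\
&\ge&3m+5n-(8+14+19+45+28-112)m\ =\ m+5n .
\end{array}
\]

\underline{Case c:} The other nine values satisfy $\lceil t/5\rceil+\lceil t/3\rceil+\lceil t/2\rceil=t+2$. Use $l=5$ with $(5,2)=(3,1)+(2,1)$. For $v=(2,1,\lceil t/2\rceil)$ we get
\[ 3n\ge2h_{1,0}+h_{5,1}+h_{3,1}+h_{2,1}+M\ge2n+\ord_v\Phi , \]
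so $\ord_v\Phi=n$. If $t$ is odd, then $2v=v_1+(4,2,t)$, which gives $2n\ge m+n$. If $t\equiv2$ mod $4$, then $v$ is isotropic with $(v,N)=\ZZ$. So $v$ is the image of $v_1$ under an isometry of $N$, and $\ord_v\Phi=m$. This leaves $t=44$, which is covered by proposition \ref{pair}.

\smallskip
Thus $m=n$ for every $n$-canonical $\Phi\ne0$. The displayed estimates now apply to each such $\Phi$ and are equalities. Hence the coefficient of $q^n$ in $\partial_{\tau_2}^{\mu_l}\phi(\tau_1,1/l)$ is nonzero. So the filtration of the $n$-canonical forms by $\mu_l$ has quotients of dimension at most one. Since $\mu_l\le nt$, we get $P_n\le nt+1$.
\ebew

\section*{Part II: Lower bounds}
\setcounter{section}{2}\setcounter{thm}{0}

Let $J_{k,t}$ denote the space of Jacobi cusp forms of weight $k$ and index $t$. Gritsenko's lift
\[ \phi\ \longmapsto\ \sum_{m\ge1}(\phi|V_m)\,\ee(mt\tau_3) \]
embeds $J_{k,t}$ into the space of cusp forms of weight $k$ for $\Gamma_t$; see \cite{G} and \cite[\S3]{GHS}. For primitive $T$ its coefficients are $a(s,r,m)=c(sm,r)$. By Freitag's criterion \cite{F}, cusp forms of weight $3$ are $1$-canonical.

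Let $s_k$ be the dimension of the space of elliptic cusp forms of weight $k$ and level one. Put $\epsilon_j=s_{2j+2}-\lfloor j^2/4t\rfloor$. By \cite{EZ,SZ},
\begin{equation}\label{dim}
\dim J_{3,t}=\sum_{j=1}^{t-1}\epsilon_j,\qquad
\dim J_{2,t}=\sum_{j=1}^{t}\epsilon_j+\left\lceil\frac{\sigma_0(t)}2\right\rceil-1 .
\end{equation}
One has $J_{2,t}\ne0$ for $t>180$ \cite[Prop.~3.1 and its proof]{GHS}. For $t\le180$ the formula shows that $J_{2,t}\ne0$ unless $t$ is one of the $57$ values in the theorem or one of the following $33$:
\begin{equation}\label{five}
46,\ 51,\ 64,\ 70,\ 80,
\end{equation}
\begin{equation}\label{rest}
\begin{array}{l}
59,62,68,69,71,75,76,78,81,87,94,95,96,98,100,104,105,\\
108,110,119,120,126,132,140,144,150,168,180.
\end{array}
\end{equation}

\begin{prop}\label{two}
If there is a cusp form $G\ne0$ of weight $2$ for $\Gamma_t$, then $\calA_t$ is of general type.
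\end{prop}

\proof
We show that $G^nH$ is $n$-canonical for every modular form $H$ of weight $n$. This suffices, since the spaces of these $H$ have cubic growth. The tensor
\[ \Sigma=G\cdot(d\tau_1\,d\tau_3-d\tau_2^2) \]
is invariant under $\Gamma_t$. Its discriminant is a constant times $G^3(dZ)^2$.

First, $G$ vanishes on the fixed surface of every reflection. Regard $\Gamma_t$ as the symplectic group of a lattice $\Xi$ of rank $4$. A reflection is given by an involution with eigenlattices $\Xi_\pm$ of rank $2$, and $2\Xi\subset\Xi_+\oplus\Xi_-$. So the subgroup $\Gamma(2)\subset{\rm SL}(\Xi_+)$ extends to $\Xi$. The fixed surface is a product of two half planes. In the first variable $G$ restricts to a cusp form of weight $2$ for $\Gamma(2)$, which must be zero.

At a point where $G\ne0$, the stabilizer preserves the nondegenerate form $\Sigma$ and contains no reflection. So each nontrivial element acts on the tangent space with eigenvalues $\pm1,\lambda,\lambda^{-1}$, where $\lambda\ne1$. By the Reid--Tai criterion \cite{T}, our forms are regular along every divisor whose centre meets $\{G\ne0\}$.

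Let $E$ be any other prime divisor on a smooth model $Y$. Let $X'$ be a smooth toroidal compactification, with normal crossing boundary, for a neat normal subgroup of $\Gamma_t$. Let $E'$ be a divisor over $E$ in the normalization of $Y$ in $\CC(X')$. We normalize its valuation $\nu$ so that it extends $\ord_E$. Orders of modular forms are measured with respect to a local generator of the modular line bundle at the centre of $E'$ on $X'$.

The cube of this line bundle is the logarithmic canonical bundle of $X'$. Let $A\ge0$ be the order of a local generator of the latter, viewed as a logarithmic form along $E'$. Then a form $\Phi$ of weight $3n$ is regular along $E$ if and only if $\nu(\Phi)+nA\ge n$.

On $X'$ the tensor $\Sigma$ is a logarithmic symmetric differential, and it vanishes wherever $G$ does. Since $\nu(G)>0$, it is a logarithmic differential vanishing along $E'$. It therefore descends to a section of ${\rm Sym}^2\Omega_Y(\log E)$ vanishing along $E$. Its discriminant vanishes there to order at least $3$, that is $3\nu(G)+2A\ge3$. Hence $\nu(G)+A\ge1$, as required.
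\ebew

The remaining cases rest on the next observation.

\begin{lemma}\label{hor}
Let $F_0,F_1,F_2$ be $1$-canonical forms whose ratios restrict to algebraically independent functions on a prime divisor $E$ of a smooth model. Then $\kappa(\calA_t)\ge2$. If some pluricanonical form vanishes along $E$, then $\calA_t$ is of general type.
\end{lemma}

\proof
The first claim is clear. If $\kappa=2$, then $E$ dominates the base of the Iitaka fibration, so it meets the general fibre. This fibre is an elliptic curve, on which $K$ has degree $0$. So $E$ lies in no pluricanonical divisor.
\ebew

We now recall theta blocks \cite{GSZ}. Let $\vartheta$ be the odd Jacobi theta function and $\vartheta_\nu=\vartheta(\tau_1,\nu\tau_2)$. For integers $\gamma_\nu$ with sum $9$ put
\[ \phi=\eta^{-3}\prod_{\nu\ge1}\vartheta_\nu^{\gamma_\nu},\qquad p_j=\sum\gamma_\nu\nu^j . \]
Suppose that $p_2=2t$ and that $\sum_{l|\nu}\gamma_\nu\ge0$ for all $l$. Then $\phi$ is a weak Jacobi form of weight $3$ and index $t$. In the tables we write a block by listing its nine subscripts, so that $112\,123\,156$ means $\eta^{-3}\vartheta_1^4\vartheta_2^2\vartheta_3\vartheta_5\vartheta_6$.

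The product expansion of $\vartheta$ gives the Newton polygon of $\phi$ in the $(s,r)$-plane. Up to the symmetries of a Jacobi form, its vertices are found by the following rule.

\begin{quote}
Start at $(1,\frac12p_1)$. Run through the reduced fractions $0<y/x<\frac12$ in increasing order, and add the vector $(y,x)$ exactly $\sum_{x|\nu}\gamma_\nu\,\nu/x$ times.
\end{quote}

So $\phi\in J_{3,t}$ if and only if these finitely many points satisfy $r^2<4st$. All blocks used below pass this test. The coefficient at a vertex is $\pm1$. The next coefficient along an edge of direction $(y,x)$ is $-\gamma_x$ times it.

\begin{lemma}\label{indep}
Let $\phi_0,\phi_1,\phi_2\in J_{3,t}$ be theta blocks whose points $(p_4,p_6)$ are not collinear. Then the ratios of their lifts are algebraically independent on $D$.
\end{lemma}

\proof
On $D$ the ratios are $\phi_1/\phi_0$ and $\phi_2/\phi_0$. The Taylor expansion of $\log(\vartheta/\tau_2)$ shows that
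\[ \log(\phi_i/\phi_0)={\rm const}+c_4\,\Delta p_4\,E_4(\tau_1)\tau_2^4+c_6\,\Delta p_6\,E_6(\tau_1)\tau_2^6+O(\tau_2^8). \]
Here $c_4,c_6$ are nonzero constants and $\Delta p_j=p_j(\phi_i)-p_j(\phi_0)$. So, up to constants, two linear combinations of these logarithms begin with $E_4\tau_2^4$ and $E_6\tau_2^6$. Their Jacobian is not zero.
\ebew

Table 3 gives such triples for nine values of $t$. Its last column shows $2\Delta p_6/\Delta p_4$ for consecutive blocks. So $\kappa(\calA_t)\ge2$ in these cases.

\medskip\noindent{\em Table 3:} Theta blocks giving $\kappa\ge2$
\[
\begin{array}{c|ccc|c}
t&\phi_0&\phi_1&\phi_2&\\ \hline
41&111\,222\,337&112\,123\,156&112\,235\,235&195,\ 105\\
47&112\,123\,347&112\,134\,156&123\,145\,235&195,\ 105\\
49&112\,112\,167&112\,123\,257&123\,145\,145&105,\ 145\\
52&112\,224\,347&112\,145\,246&145\,224\,235&195,\ 105\\
55&112\,134\,257&112\,145\,156&134\,145\,145&195,\ 105\\
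63&123\,134\,167&123\,235\,347&134\,156\,235&105,\ 195\\
66&123\,123\,268&123\,156\,246&235\,235\,246&195,\ 105\\
84&123\,246\,358&134\,167\,246&235\,246\,347&255,\ 105\\
90&123\,156\,268&235\,235\,268&156\,156\,246&105,\ 231
\end{array}
\]

\begin{prop}\label{quad}
For the values of $t$ in {\rm(\ref{rest})} the space $\calA_t$ is of general type.
\end{prop}

\proof
For a quadruple $a$ put
\[ a^+=\tfrac12(a_1+a_2+a_3+a_4,\ a_1+a_2-a_3-a_4,\ a_1-a_2+a_3-a_4,\ a_1-a_2-a_3+a_4). \]
Define $a^-$ in the same way, with $a_4$ replaced by $-a_4$. Let $\theta_2,\theta_3,\theta_4$ be the even theta functions. Write $\vartheta[a]=\prod_j\vartheta_{a_j}$ and $\theta_i[a]=\prod_j\theta_i(\tau_1,a_j\tau_2)$. Riemann's theta relations \cite[I.5]{M} give
\begin{equation}\label{riem}
\theta_i[a^+]-\theta_i[a^-]=\pm\,\vartheta[a],
\end{equation}
with a sign depending only on $i$.

Table 4 lists seven quadruples, labelled by their index $\frac12\sum a_j^2$. The signs of the entries of $a^\pm$ are suppressed. The last two columns describe the convex hull of the Newton polygons of $\vartheta[a^+]$ and $\vartheta[a^-]$. They give its starting value of $r$ and its edges $y/x$, with multiplicities written as exponents.

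\medskip\noindent{\em Table 4:} Quadruples
\[
\begin{array}{c|c|cc|c|l}
&a&a^+&a^-&r&\mbox{edges}\\ \hline
21&1,1,2,6&2,2,3,5&1,3,4,4&6&\frac15,(\frac13)^2\\[1mm]
30&2,2,4,6&1,1,3,7&1,3,5,5&7&\frac16,\frac14,(\frac13)^2,\frac37\\[1mm]
39&1,2,3,8&2,3,4,7&1,4,5,6&8&\frac17,(\frac14)^2,(\frac13)^2,\frac25\\[1mm]
49&3,3,4,8&2,2,3,9&1,5,6,6&9&\frac18,\frac29,(\frac13)^4,\frac25\\[1mm]
51&1,4,6,7&1,2,4,9&2,3,5,8&9&\frac18,\frac15,(\frac14)^2,(\frac13)^3,\frac37\\[1mm]
57&2,5,6,7&1,2,3,10&3,4,5,8&10&\frac18,(\frac15)^2,\frac27,(\frac13)^2,(\frac25)^2\\[1mm]
63&1,5,6,8&1,3,4,10&2,4,5,9&10&\frac19,(\frac15)^2,(\frac14)^2,(\frac13)^3,(\frac25)^2
\end{array}
\]

Table 5 assigns to each $t$ two quadruples $a,b$ and a factor $W$. The entry $\nu$ stands for $W=\vartheta_\nu$, and $\frac{3\cdot5}2$ stands for $W=\vartheta_3\vartheta_5/\vartheta_2$.

\medskip\noindent{\em Table 5:} The pairs $t\ (W)$ belonging to each choice of $a,b$
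\[
\begin{array}{c|l}
a,b&t\ (W)\\ \hline
21,30&59\ (4),\quad69\ (6)\\[1mm]
21,39&62\ (2),\quad68\ (4),\quad75\ (\frac{3\cdot5}2),\quad76\ (\frac{4\cdot5}3),\quad78\ (6),\quad110\ (10),\quad132\ (12)\\[1mm]
21,57&150\ (12)\\[1mm]
30,39&71\ (2),\quad87\ (6)\\[1mm]
30,49&81\ (2)\\[1mm]
30,57&95\ (4),\quad105\ (6),\quad119\ (8)\\[1mm]
39,39&96\ (6)\\[1mm]
39,51&108\ (6)\\[1mm]
39,57&94\ (\frac{1\cdot2}3),\quad98\ (2),\quad100\ (\frac{1\cdot4}3),\quad104\ (4),\quad168\ (12)\\[1mm]
39,63&120\ (6)\\[1mm]
51,51&144\ (\frac{6\cdot8}4)\\[1mm]
51,57&126\ (6),\quad140\ (8),\quad180\ (12)
\end{array}
\]

In each case the four blocks
\[ \phi_{\pm\pm}=\eta^{-3}\,W\,\vartheta[a^\pm]\,\vartheta[b^\pm] \]
lie in $J_{3,t}$. To check all four at once, add the data of $W$ to the two rows of table 4. For $t=59$, for instance, the vertices are
\[ (1,15),\ (2,21),\ (3,26),\ (5,34),\ (9,46),\ (12,53), \]
and $4st-r^2$ takes the values $11,31,32,24,8,23$.

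Passing from $a^-$ to $a^+$ increases $(p_4,p_6)$ by
\[ a_1a_2a_3a_4\cdot\bigl(12,\ 15\textstyle\sum a_j^2\bigr). \]
So lemma \ref{indep} applies whenever $a\ne b$. For $t=96$ and $t=144$ the points of the $\phi_{\pm\pm}$ span a line. Here we add the blocks with subscripts
\[ (1,2,3,\,1,3,4,\,4,6,10)\qquad\mbox{and}\qquad(1,2,3,\,2,4,6,\,5,7,12) \]
respectively. They are cusp forms, and their points are off that line. By lemma \ref{hor} it now suffices to find a bicanonical form which vanishes on $D$.

Let $F_{\pm\pm}$ be the lifts and consider
\[ \Phi=F_{++}F_{--}-F_{+-}F_{-+}. \]
Its second Fourier--Jacobi coefficient is zero. The third is $\phi_{++}\phi_{--}$ times
\[ \Psi=\psi_{++}+\psi_{--}-\psi_{+-}-\psi_{-+},\qquad\psi=(\phi|V_2)/\phi . \]
We must show that $\Psi\ne0$. Quotients of this kind also occur in \cite{GPY}. We have
\[ \phi|V_2=4\phi(2\tau_1,2\tau_2)+\tfrac12\phi(\tfrac{\tau_1}2,\tau_2)+\tfrac12\phi(\tfrac{\tau_1+1}2,\tau_2), \]
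so the product expansions give
\[ \psi=\frac1{2\eta^{12}}\sum_{i=2}^4(-1)^i\,\theta_i(\tau_1,0)^3\prod_\nu\theta_i(\tau_1,\nu\tau_2)^{\gamma_\nu}. \]
Let $W_i$ be obtained from $W$ by replacing $\vartheta$ with $\theta_i$. Applying (\ref{riem}) to both $a$ and $b$ we find
\[ \Psi=\frac{\vartheta[a]\,\vartheta[b]}{2\eta^{12}}\sum_{i=2}^4(-1)^i\,\theta_i(\tau_1,0)^3\,W_i . \]
Now let $\gamma_\nu$ and $p_j$ refer to $W$ alone, and put $\xi=2\pi\tau_2$. The coefficient of $q^{1/2}$ in the last sum is
\[ 16\prod_\nu\cos(\nu\xi/2)^{\gamma_\nu}-12-4\sum_\nu\gamma_\nu\cos\nu\xi=\frac{p_2^2-2p_4}8\,\xi^4+O(\xi^6). \]
For $W=\vartheta_\nu$ we have $p_2^2-2p_4=-\nu^4$. For $t=75,76,94,100,144$ the values are $-480$, $-576$, $144$, $-288$, $-3216$. So $\Psi\ne0$.
\ebew

For the values in (\ref{five}) we shall find base points of the canonical system. Table 6 gives, for each $t$, a vector $v$, three exponents $(s,r)$ and three blocks. Below each block are its coefficients $c(s,r)$ at these exponents, up to a common sign. In each of the first five rows the resulting matrix is invertible. The last row will be used afterwards.

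\medskip\noindent{\em Table 6:} Coefficients of theta blocks
{\small\[
\begin{array}{c|c|c|ccc}
t&v&(s,r)&\multicolumn{3}{c}{\mbox{blocks and coefficients}}\\ \hline
46&(7,3,61)&(8,38),(6,33),(9,40)&112\,156\,224&134\,145\,224&123\,224\,336\\
&&&1,-1,-3&1,-1,-2&1,0,-3\\ \hline
51&(7,2,31)&(4,28),(3,24),(5,31)&123\,134\,156&134\,235\,235&224\,224\,336\\
&&&1,-1,-2&1,-1,-3&1,-2,-2\\ \hline
80&(9,2,37)&(4,35),(3,30),(5,39)&156\,224\,347&134\,235\,448&145\,156\,246\\
&&&1,-1,-2&0,1,0&0,0,1\\ \hline
70&(8,1,10)&(1,16),(1,15),(2,23)&145\,224\,347&112\,246\,257&112\,235\,448\\
&&&1,-1,-1&0,1,0&0,1,-1\\ \hline
64&(7,1,10)&(1,15),(2,22),(6,39)&112\,134\,448&134\,224\,257&145\,156\,224\\
&&&0,1,0&1,-1,0&1,0,-1\\ \hline
72&(7,1,11)&(1,16),(2,23)&123\,246\,347&134\,156\,246&\\
&&&1,-1&1,0&
\end{array}
\]}

We also need a remark on stabilizers. An element of $\Gamma_t$ fixing a point of $\calS_2$ acts on the tangent space with eigenvalues $\alpha^2,\alpha\beta,\beta^2$, where $\alpha^{\pm1},\beta^{\pm1}$ are its own eigenvalues. If it acts as a scalar, then $\alpha=\beta$, and $\alpha+\alpha^{-1}$ is rational. So {\em the scalar has order at most $3$.}

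\begin{prop}\label{base}
For $t=46,51,64,70,80$ the space $\calA_t$ is of general type.
\end{prop}

\proof
\underline{Case a:} $t=64$. We have $2v=v_1+(6,1,11)+(8,1,8)$. So the exponents of a cusp form satisfy $\langle T,v\rangle\ge2$, and all canonical forms vanish along $D_v$. Equality holds only for the three non-collinear exponents $(1,15,1)$, $(2,22,1)$ and $(3,39,2)$. By table 6 there are three lifts whose leading terms along $D_v$ are these three monomials. Now apply lemma \ref{hor}.

\underline{Case b:} $t=46,51,70,80$. For $t=46,51,80$ we have $d=Q(v)=13$. Moreover $v=v_1+v_2+v_3$ for a basis of $N$ contained in $N^+$, where $v_2,v_3$ are respectively
\[ (2,1,23),(5,2,37);\qquad(3,1,17),(4,1,13);\qquad(4,1,20),(5,1,16). \]
For these $t$ put $h=3$. For $t=70$ we have $d=10$, the vector $v$ is admissible, and
\[ v=v_1+(8,1,9)=(1,0,0)+(7,1,10). \]
Here put $h=2$.

These decompositions show that the exponents of a cusp form satisfy $\langle T,v\rangle\ge h$, with equality only for one exponent $T_0$. They also show that the exponents with $\langle T,v\rangle=h+1$ lie in a set of three linearly independent vectors. For $t=70$ these are $(1,15,1)$, $(2,23,1)$ and $(2,33,2)$. Table 6 lists $T_0$ and two of the three, all with $m=1$. So there are lifts $F_0,F_1,F_2$ such that $a(T_0)\ne0$ for $F_0$ only, and such that $F_1$ and $F_2$ have linearly independent terms $f_{h+1}$.

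We restrict to $C_v$ and use lemma \ref{curve}. A nonzero form of weight $6$ for $\Gamma_0(d)$ has $7$ zeros if $d=13$, and $9$ if $d=10$. For the restriction of a cusp form, the cusps account for at least $6$ and $8$ of these respectively. The two elliptic points of order $2$ account for at least $\frac12$ each, so no other zero is possible. Hence $F_0(\tau v)$ has a simple zero at an elliptic point $\tau_0$ of order $2$, and $F_1,F_2$ vanish on $C_v$.

The conjugates $F_i|g$ of lemma \ref{curve}, for $i=1,2$, also vanish on $C_v$, so they have $a(T_0)=0$. Thus the coefficients of the linear terms $(F_i)_1$ have weight $8$ and order at least $h+1$ at every cusp. For $d=10$ this uses up all $12$ zeros. For $d=13$ there are $\frac{28}3$ zeros. The cusps take $8$ of them, and each of the two elliptic points of order $3$ takes $\frac23$. Therefore
\[ (F_i)_1=\ell_i(u)\,G_8(\tau),\qquad i=1,2, \]
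for a single form $G_8$ with $G_8(\tau_0)\ne0$.

Up to a common constant, $\ell_i$ is the gradient $\sum a(T)\,T$ of the term $f_{h+1}$ of $F_i$. This gradient vanishes on $v$, because $f_{h+1}(0)=0$. Since the three exponents are linearly independent, it determines $f_{h+1}$. So $\ell_1$ and $\ell_2$ are linearly independent on $v^\perp$.

We have shown that $F_0,F_1,F_2$ are local coordinates centred at the point $\tau_0v$. The stabilizer of this point multiplies them by a common factor. So it acts on the tangent space by scalars, and its image has order $\rho\le3$. Blow up the point and pass to the quotient. The exceptional divisor is a plane with homogeneous coordinates $F_0,F_1,F_2$. The forms $F_i\,dZ$ vanish along it to order $4/\rho-1>0$. Again lemma \ref{hor} applies.
\ebew

\begin{prop}\label{last}
We have $\kappa(\calA_{72})\ge2$.
\end{prop}

\proof
Take $v,v_2,v_3$ from table 2, so that $d=5$ and $2v=v_1+v_2+v_3$. Let $F_0,F_1$ be a general basis of the pencil spanned by the two lifts in table 6.

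The exponents of a cusp form satisfy $\langle T,v\rangle\ge2$. Equality holds only for the linearly independent vectors $(1,16,1)$, $(2,23,1)$ and $(3,41,2)$. Forms of weight $6$ and $8$ for $\Gamma_0(5)$ have $3$ and $4$ zeros. As in case b above, it follows that $F_0$ and $F_1$ vanish on $C_v$, with
\[ (F_i)_1=\ell_i(u)\,\eta(\tau)^8\eta(5\tau)^8 \]
and $\ell_0,\ell_1$ linearly independent.

Let $X$ be the toroidal compactification defined by the convex hulls of the positive lattice vectors. On $N^+$ the linear form $3x-40y+2z$ has minimum $2$, because $3x+2z\ge\sqrt{1728}\,|y|$. The minimum is attained exactly at $v_1,v_2,v_3$. So these vectors span a cone of the fan, and its chart is $\CC^3/\pm1$. Let $C\subset X$ be the closure of the image of $C_v$. The cusp $\infty$ of $X_0(5)$ maps to the origin of this chart. The other cusp maps to a conjugate of that point under ${\rm O}^+(L)$.

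Near each point of $C$ we therefore have $X=V/H$, with $V$ smooth and $H$ finite, and
\[ F_0\,dZ=u_0\,\Omega,\qquad F_1\,dZ=u_1\,\Omega . \]
Here $\Omega$ is a volume form on $V$, and $u_0,u_1$ are coordinates which cut out the preimage of $C$.

We claim that $H\subset\{\pm1\}$. Each element acts on the normal plane of the curve by a scalar $\mu$. At the cusps this excludes any permutation of the $v_i$, which proves the claim there. At an interior point let $\lambda$ be the eigenvalue along the curve. The action is conformal for $Q$, so $\lambda^2=\mu^2$. It preserves $u_0\Omega$, so $\lambda\mu^3=1$. Since there is no scalar of order $4$, these equations force $\lambda=\mu=\pm1$.

Let $S$ be the component of $\{F_0=0\}$ which contains $C$. Along $C$ it has at most $A_1$-singularities. Since $F_0$ is general, the form
\[ \omega=\frac{F_1\,dZ}{d(F_0/F_1)} \]
is regular on a resolution of $S$. Near $C$ it equals $u_1^2\,\Omega/du_0$. So $K_S=2K_X|_S=2C$ near $C$.

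On $X_0(5)$ the bundle of modular forms of weight $3$ has degree $3$. At each of the two cusps, the three boundary divisors have order $\frac12$ each. Hence $K_X.C=3-2\cdot\frac32=0$, and so $C^2=0$ on $S$. Take a resolution of $S$ which is minimal along $C$. On it, the divisor of $\omega$ contains the pullback of $2C$, a nonzero effective divisor of square zero.

Suppose that $\kappa(\calA_{72})=1$. Then $S$ is birational to a general fibre of the Iitaka fibration, so $\kappa(S)=0$. But on such a surface an effective canonical divisor is exceptional over the minimal model, and its support is negative definite. This is a contradiction.
\ebew

\noindent{\em Proof of the theorem.}
The upper bounds are propositions \ref{low} and \ref{one} for the first three lines, and propositions \ref{triangle} and \ref{pair} for the fourth. By (\ref{dim}) we have $\dim J_{3,t}\ge1$ in the second line and $\dim J_{3,t}\ge2$ in the third. This gives $\kappa\ge0$ and $\kappa\ge1$ respectively. In the fourth line $\kappa\ge2$ by table 3 and proposition \ref{last}. Every other $t$ either has $J_{2,t}\ne0$ or occurs in (\ref{five}) or (\ref{rest}). Then $\calA_t$ is of general type by proposition \ref{two}, \ref{base} or \ref{quad}.
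\ebew

\begin{thebibliography}{AMRT}

\bibitem[A]{A} Aoki H., Estimating Siegel modular forms of genus 2 using Jacobi forms, {\em J. Math. Kyoto Univ.} 40 (2000) 581--588

\bibitem[AMRT]{AMRT} Ash A., Mumford D., Rapoport M., Tai Y., {\em Smooth Compactification of Locally Symmetric Varieties}, Math Sci Press, Brookline (1975)

\bibitem[E]{E} Erdenberger C., The Kodaira dimension of certain moduli spaces of abelian surfaces, {\em Math. Nachr.} 274--275 (2004) 32--39

\bibitem[EZ]{EZ} Eichler M., Zagier D., {\em The Theory of Jacobi Forms}, Birkh\"auser, Boston (1985)

\bibitem[F]{F} Freitag E., {\em Siegelsche Modulfunktionen}, Springer, Berlin (1983)

\bibitem[G]{G} Gritsenko V., Irrationality of the moduli spaces of polarized abelian surfaces, in: {\em Abelian Varieties (Egloffstein 1993)}, de Gruyter, Berlin (1995) 63--81

\bibitem[GH 1]{GH1} Gritsenko V., Hulek K., Appendix to \cite{G}, ibid., 83--84

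\bibitem[GH 2]{GH2} Gritsenko V., Hulek K., Minimal Siegel modular threefolds, {\em Math. Proc. Cambridge Philos. Soc.} 123 (1998) 461--485

\bibitem[GHS]{GHS} Gritsenko V., Hulek K., Sankaran G.K., Hirzebruch--Mumford proportionality and locally symmetric varieties of orthogonal type, {\em Doc. Math.} 13 (2008) 1--19

\bibitem[GP]{GP} Gross M., Popescu S., Calabi--Yau threefolds and moduli of abelian surfaces I, {\em Compositio Math.} 127 (2001) 169--228; II, {\em Trans. Amer. Math. Soc.} 363 (2011) 3573--3599

\bibitem[GPY]{GPY} Gritsenko V., Poor C., Yuen D., Borcherds products everywhere, {\em J. Number Theory} 148 (2015) 164--195

\bibitem[GS]{GS} Gritsenko V., Sankaran G.K., Moduli of abelian surfaces with a $(1,p^2)$ polarisation, alg-geom/9404009

\bibitem[GSZ]{GSZ} Gritsenko V., Skoruppa N.-P., Zagier D., Theta blocks, {\em J. Eur. Math. Soc.} 28 (2026) 113--169

\bibitem[HS 1]{HS1} Hulek K., Sankaran G.K., The Kodaira dimension of certain moduli spaces of abelian surfaces, {\em Compositio Math.} 90 (1994) 1--35

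\bibitem[HS 2]{HS2} Hulek K., Sankaran G.K., The geometry of Siegel modular varieties, math/9810153

\bibitem[LW]{LW} Li J., Wang H., On the vanishing order of Jacobi forms at infinity, arXiv:2506.16083

\bibitem[M]{M} Mumford D., {\em Tata Lectures on Theta I}, Birkh\"auser, Boston (1983)

\bibitem[O]{O} O'Grady K., On the Kodaira dimension of moduli spaces of abelian surfaces, {\em Compositio Math.} 72 (1989) 121--163

\bibitem[PY]{PY} Poor C., Yuen D., Restriction of Siegel modular forms to modular curves, {\em Bull. Austral. Math. Soc.} 65 (2002) 239--252

\bibitem[S 1]{S1} Sankaran G.K., Moduli of polarised abelian surfaces, {\em Math. Nachr.} 188 (1997) 321--340

\bibitem[S 2]{S2} Sankaran G.K., A supersingular coincidence, arXiv:2009.11379

\bibitem[SZ]{SZ} Skoruppa N.-P., Zagier D., Jacobi forms and a certain space of modular forms, {\em Invent. Math.} 94 (1988) 113--146

\bibitem[T]{T} Tai Y., On the Kodaira dimension of the moduli space of abelian varieties, {\em Invent. Math.} 68 (1982) 425--439

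\bibitem[Z]{Z} Zintl J., Invariants of moduli spaces of abelian surfaces, arXiv preprint (1999)

\end{thebibliography}
\end{document}
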